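\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}
\begin{center}
{\Large\bf Well-posedness of the wave equation with a Lipschitz moving crack tip
and its application to the existence of dynamic crack growth
under Griffith's criterion}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We first consider the wave equation in a plane domain with a crack whose tip moves
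along a smooth curve. For every uniformly subsonic Lipschitz motion and all data of
finite energy, we prove that there is a unique solution, that it has a stress
intensity factor in $L^2$, and that it satisfies an exact energy balance.
We then couple the equation with Griffith's criterion. Solutions are constructed for
all data of finite energy and for all time, until the path is used up, when the path
is straight or the material has a subsonic limiting crack speed. For a curved path
without a limiting speed, they are constructed locally in time for regular data.
No bound on the acceleration of the tip is imposed.
\end{abstract}

\section{Introduction}
This paper is concerned with a crack running along a given curve in an elastic body
under antiplane shear. Let $\Omega\subset\R^2$ be the cross section of the body,
$\gamma$ a curve parametrized by arc length, and $\Gamma_s$ the part of the curve up
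to $\gamma(s)$. If the tip is at $\gamma(\ell(t))$, the displacement $u$ solves
\begin{equation}\label{W}
\begin{cases}
 \ddot u=\Delta u+f &\text{in}\quad\Omega\setminus\Gamma_{\ell(t)},\\
 u=0 &\text{on}\quad\partial_D\Omega,\\
 \partial_\nu u=0 &\text{on}\quad
   (\partial\Omega\setminus\partial_D\Omega)\cup\Gamma_{\ell(t)},\\
 (u,\dot u)|_{t=0}=(u_0,u_1).
\end{cases}
\end{equation}
The function $\ell$ is unknown as well. It is governed by Griffith's criterion
\begin{equation}\label{Gr}
 0\le\dot\ell<1,\qquad G\le G_c,\qquad (G-G_c)\dot\ell=0,
\end{equation}
where $G_c$ is the toughness of the material and $G(t)$ is the dynamic energy release
rate. For regular solutions $G=\frac\pi4k^2$, where $k(t)$ is the coefficient of the
square root singularity of $u$ at the tip. Our first aim is to solve \eqref{W}, and to
give a meaning to $G$, when $\ell$ is only Lipschitz continuous and the data have only
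finite energy. Our second aim is to solve the coupled problem \eqref{W}--\eqref{Gr}.

\medskip
For a straight crack in an unbounded body, Kostrov \cite{Ko} and Eshelby \cite{Es}
found explicit formulas which reduce \eqref{Gr} to an ordinary differential equation;
see also Freund \cite{Fr}. In a general domain with $\ell$ given, weak solutions of
\eqref{W} were constructed by Dal Maso and Larsen \cite{DL}. Uniqueness and the energy
balance were obtained by Nicaise and S\"andig \cite{NS}, Dal Maso and Lucardesi
\cite{DLu}, and Caponi, Lucardesi, and Tasso \cite{CLT}, for motions with several
bounded derivatives. The existence problem for the coupled system is discussed by
Larsen \cite{La}. The closest results known to us are those of Dal Maso, Larsen, and
Toader \cite{DLT1,DLT2}. They prescribe bounds on the speed and on higher derivatives
of $\ell$, and replace the inequality $G\le G_c$ by a weak maximal dissipation
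condition within this class. The full criterion was treated for a one-dimensional
peeling model by Dal Maso, Lazzaroni, and Nardini \cite{DLN}. We know of no earlier
existence theorem for \eqref{W}--\eqref{Gr} on a curved path, nor of one for all time
and general data in a bounded body.

\medskip
The first difficulty is that $k$ is a localized term: it is a trace at the tip and is
not bounded by the energy. A term of this kind is treated by Iguchi and Takayama \cite{IT}.
They consider a hyperbolic system whose right-hand side contains the trace $u'(1,t)$,
and add a drift $\varepsilon s\dot u'$ to it. The drift puts the square of a trace
into the energy identity, after which the localized term is of lower order.
In our problem such a drift can be introduced without changing the equation.
We observe $u$ in a frame which slides along the path with velocity $\varepsilon$.
The energy in this frame is dissipated at the rate $\frac\pi4(\dot\ell-\varepsilon)k^2$,
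which bounds $k$ in $L^2$ independently of $\ddot\ell$. The underlying identity is the
classical one for the dynamic $J$-integral \cite{Fr}. The drift also yields
uniqueness, and its use with both signs of $\varepsilon$ yields the energy balance for
Lipschitz motions.

The second difficulty is that $k$ is not continuous under uniform convergence of
$\ell$. Following \cite{Ko,Es}, we therefore work with
\begin{equation}\label{defa}
 K=a(\dot\ell)k,\qquad a(v)=\Bigl(\frac{1+v}{1-v}\Bigr)^{1/4}.
\end{equation}
We define $K$ by pairing $u$ with a weight function, in the spirit of Bueckner
\cite{Bu} and Freund and Rice \cite{FR}. We then split it into a principal part,
determined by the data and the present position of the tip, and a lower order part.
On a curved path this requires showing that waves emitted by the tip, including those
gliding along the crack, do not come back to it for some time.

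\medskip
The paper is arranged as follows. Section \ref{s2} contains the statements,
Theorems \ref{Th1}, \ref{Th2}, and \ref{Th3}. In Section \ref{s3} we prove weak
stability and uniqueness, and in Section \ref{s4} the energy estimate with a drift.
In Section \ref{s5} we construct approximate outgoing waves, which are used in
Section \ref{s6} to estimate $K$. The theorems are proved in Sections \ref{s7} and
\ref{s8}.

\medskip\noindent
{\bf Notation}. The inner product and norm of $L^2=L^2(\Omega)$ are written
$(\cdot,\cdot)$ and $\|\cdot\|$. A dot stands for $\partial_t$. Gradients are taken
off the crack. We write $p\lesssim q$ if $p\le Cq$ with an inessential constant $C$.

\section{Main results}\label{s2}
\begin{assumption}\label{A1}
$\Omega$ is a bounded Lipschitz domain and $\partial_D\Omega$ is a Borel subset of
$\partial\Omega$. The curve $\gamma\colon[-b,L+b]\to\overline\Omega$, where $b,L>0$,
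is simple and smooth, $|\gamma'|=1$, and $\gamma(s)\in\Omega$ for $s>-b$.
With $\Gamma_s=\gamma([-b,s])$, the set $\Omega\setminus\Gamma_L$ is a finite union of
Lipschitz domains.
\end{assumption}

This is assumed throughout. Let $V_s$ be the space of functions in
$H^1(\Omega\setminus\Gamma_s)$ which vanish on $\partial_D\Omega$. For $s\le L$ these
are increasing closed subspaces of $V=V_L$.

Let $\nu$ be the unit normal and $\kappa$ the curvature of $\gamma$. In a thin
neighborhood of $\gamma([-b/2,L+b/2])$ we give the point $\gamma(x)+n\nu(x)$ the
coordinates $z=(x,y)$, where $y=n-\frac12\kappa(x)n^2$. These coordinates preserve
area, and
\begin{equation}\label{coord}
 \Delta=\nabla_z\cdot A(z)\nabla_z,\qquad A=A^{\rm T},\qquad A(x,0)=\Id .
\end{equation}
Let $X=\vartheta\partial_x$, where $0\le\vartheta\le1$ is a cutoff function supported
in this neighborhood and equal to $1$ near $[0,L]\times\{0\}$. For
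$\varepsilon\in\R$ we put
\[
 \E=\tfrac12(\|\dot u\|^2+\|\nabla u\|^2),\qquad
 \E_\varepsilon=\E+\varepsilon(\dot u,Xu),
\]
\[
 \B=\int_\Omega\Bigl\{\tfrac12(|\nabla u|^2-\dot u^2)\operatorname{div}X
   -\sum_{i,j}\partial_iX^j\,\partial_iu\,\partial_ju\Bigr\}.
\]
The same letters denote the associated symmetric bilinear forms.

\begin{definition}
Let $\ell\colon[0,T]\to[0,L]$ be continuous. We call $u$ a weak solution if
$(u,\dot u)$ is weakly continuous in $V\times L^2$, $u(t)\in V_{\ell(t)}$, and
\begin{equation}\label{weak}
 (\dot u,\varphi)\big|_{t_0}^{t_1}
 =\int_{t_0}^{t_1}\{(\dot u,\dot\varphi)-(\nabla u,\nabla\varphi)+(f,\varphi)\}\dd t
\end{equation}
for all $t_0<t_1$ and all $\varphi\in L^2(0,T;V)\cap H^1(0,T;L^2)$ with
$\varphi(t)\in V_{\ell(t)}$ a.e. We say that $u$ has the energy release rate
$G\in L^1(0,T)$ if, for every $\varepsilon$ and $\vartheta$ and for a.e.\ $t$,
\begin{equation}\label{bal}
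 \E_\varepsilon\big|_0^t=\int_0^t\{(\varepsilon-\dot\ell)G+\varepsilon\B
   +(f,\dot u+\varepsilon Xu)\}\dd t'.
\end{equation}
\end{definition}

The coefficient of $\varepsilon$ in \eqref{bal} says that $G$ is the dynamic
$J$-integral. It determines $G$ uniquely, also when the tip is at rest.
The case $\varepsilon=0$ is the energy balance.

We say that $\sd=(u_0,u_1,f)$ are \emph{data of finite energy} if
$u_0\in V_{\ell(0)}$, $u_1\in L^2$, and $f\in L^2(0,T;L^2)$, and we write $\|\sd\|$
for the corresponding norm. We call them \emph{strong data} if in addition
$u_1\in V_{\ell(0)}$, $f\in H^1((0,T)\times\Omega)$, $\Delta u_0\in L^2$, and
$(\nabla u_0,\nabla\varphi)=-(\Delta u_0,\varphi)$ for all $\varphi\in V_{\ell(0)}$.
Strong data are dense among data of finite energy.

We next define the localized term. Let $(r,\theta)$, $|\theta|<\pi$, be polar
coordinates in the $z$-plane centered at $(s,0)$, and put
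\[
 (\M_sg)(r)=\frac1\pi\int_{-\pi}^\pi r^{1/2}g(r,\theta)\sin\frac\theta2\dd\theta .
\]
We fix $\rho\in C_0^\infty((1,2))$ with $\int\rho=1$ and $\int r^j\rho\dd r=0$ for
$1\le j\le16$. For small dyadic $h$ let $\rho_h=h^{-1}\rho(\cdot/h)$ and
\begin{equation}\label{defK}
 K_h(t)=\int_0^\infty\rho_h(r)
 \bigl\{\partial_r\M_{\ell(t)}u(t)+\M_{\ell(t)}\dot u(t)\bigr\}\dd r .
\end{equation}
For a straight crack at rest and $f=0$, the function $r^{-1}\M_su$ is a radial wave
in $\R^3$, and $K_h$ measures its incoming part.

Our first theorem gives the well-posedness of \eqref{W}.

\begin{theorem}\label{Th1}
Let $\ell\colon[0,T]\to[0,L]$ be Lipschitz continuous with
$\|\dot\ell\|_{L^\infty}<1$. For any data of finite energy, \eqref{W} has exactly one
weak solution, and $(u,\dot u)\in C([0,T];V\times L^2)$. As $h\to0$, $K_h$ converges
in $L^2(0,T)$ to a function $K$, and \eqref{bal} holds for every $t$ with
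\begin{equation}\label{GK}
 G=\frac\pi4\sqrt{\frac{1-\dot\ell}{1+\dot\ell}}\,K^2 .
\end{equation}
\end{theorem}

We turn to the coupled problem, with $\ell(0)=0$. We begin with materials whose
toughness may depend on the speed and which have a limiting crack speed.

\begin{assumption}\label{A2}
$0<v_*<1$, and $G_c\colon[0,L]\times[0,v_*]\to(0,\infty]$ is continuous.
Moreover, $G_c(s,v)$ is nondecreasing in $v$ and finite for $v<v_*$.
\end{assumption}

\begin{theorem}\label{Th2}
Let Assumption \ref{A2} hold. For any $T>0$ and any data of finite energy there is a
Lipschitz function $\ell\colon[0,T]\to[0,L]$, with $\ell(0)=0$ and
$0\le\dot\ell\le v_*$, such that the solution of \eqref{W} satisfies
\begin{equation}\label{Gr2}
 G\le G_c(\ell,\dot\ell)\quad\text{if }\dot\ell<v_*,\qquad
 G\ge G_c(\ell,\dot\ell)\quad\text{if }\dot\ell>0
\end{equation}
for a.e.\ $t$ with $\ell(t)<L$. In particular, if $G_c(\cdot,v_*)=\infty$, then
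\eqref{Gr} holds for a.e.\ such $t$.
\end{theorem}

The last theorem concerns the classical criterion, with no limiting speed.

\begin{theorem}\label{Th3}
Let $G_c=G_c(s)$ be positive and continuous on $[0,L]$.
\begin{enumerate}
\item[\rm(i)] Suppose that $\gamma$ is a line segment. For any $T>0$ and any data of
finite energy there are a Lipschitz function $\ell\colon[0,T]\to[0,L]$ with
$\ell(0)=0$ and a weak solution of \eqref{W} which has an energy release rate, such
that \eqref{Gr} holds for a.e.\ $t$ with $\ell(t)<L$.
\item[\rm(ii)] Let $\gamma$ be arbitrary. For any strong data there are $T_1>0$ and
$\ell\in C^1([0,T_1])$ with $\ell(0)=0$ such that the solution of \eqref{W} satisfies
\eqref{Gr} on $[0,T_1]$.
\end{enumerate}
\end{theorem}

\begin{remark}
Two questions are not settled here. We do not prove uniqueness for the coupled
problem. Also, for a curved path we do not pass to the limit $v_*\to1$. Thus, if the
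path is curved and $G_c$ does not depend on the speed, the global solution of
Theorem \ref{Th2} may have $G>G_c$ at times when $\dot\ell=v_*$.
\end{remark}

\section{Basic properties of weak solutions}\label{s3}
In Sections \ref{s3}--\ref{s7} we fix $c\in(0,1)$ and work on intervals
$I=[t_0,t_1]$ of length at most $1$, with data given at $t_0$. A \emph{motion} is a
function $\ell\colon I\to[0,L]$ whose Lipschitz constant is less than $c$. It need not
be monotone, so time can be reversed. A \emph{smooth motion} is a motion of class
$C^\infty$ which is constant near $t_0$ and $t_1$. By a small change of the time
variable and a mollification, every motion is a limit in $W^{1,1}$ of smooth motions
with the same values at $t_0$ and $t_1$. Constants may depend on $c$ and on the
geometry, but not on the motion or on $I$.

We fix $\varepsilon_0\in(c,1)$ and take the support of $\vartheta$ so thin that
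$\varepsilon_0\sup|X|<1$. Then $\E_\varepsilon$ is equivalent to $\E$ for
$|\varepsilon|\le\varepsilon_0$. Let $\Theta_\sigma$ be the flow of $X$. Composition
with $\Theta_\sigma$ maps $V_s$ onto $V_{s-\sigma}$ when $s$ and $s-\sigma$ are near
$[0,L]$.

\begin{lemma}\label{Llim}
Let continuous functions $\ell_n$ converge uniformly to $\ell$. Let $u_n$ be weak
solutions for $\ell_n$ with a common force $f$ and with $(u_n,\dot u_n)$ uniformly
bounded in $V\times L^2$. Then a subsequence converges weakly in $V\times L^2$, at
every time, to a weak solution for $\ell$.
\end{lemma}

\begin{proof}
Since $\ddot u_n$ is bounded in $L^2(I;V_0')$, the Arzel\`a--Ascoli theorem gives the
subsequence and a weakly continuous limit. Let $\sigma>0$ be small. For large $n$ we
have $u_n(t)\circ\Theta_\sigma\in V_{\ell(t)}$. Likewise, if $\varphi$ is a test
function for $\ell$, then $\varphi\circ\Theta_\sigma$ is one for $\ell_n$. We let
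$n\to\infty$ and then $\sigma\to0$.
\end{proof}

Let $\sigma(t)$ be smooth with $|\dot\sigma|\le c$, and put
$w=u\circ\Theta_{\sigma(t)}$. The bilinear form on the right of \eqref{weak} becomes
\begin{equation}\label{frame}
 \int_\Omega\{J(\dot w-\dot\sigma Xw)(\dot\varphi-\dot\sigma X\varphi)
   -P\nabla w\cdot\nabla\varphi\},
\end{equation}
where $J>0$ and $P$ are smooth and $P-\dot\sigma^2JX\otimes X$ is uniformly positive
definite.

\begin{lemma}\label{Luniq}
For a given motion and given data there is at most one weak solution.
\end{lemma}

\begin{proof}
We may assume that the data vanish and that $I$ is short. We take
$\sigma=c(t-t_0)$. Then $w(t)\in V_{\ell(t)-\sigma(t)}$, and these spaces decrease
in time. Put $Y(t)=\int_{t_0}^tw$. For $t'\in I$ the function
$\varphi(t)=Y(t)-Y(t')$ is therefore admissible on $[t_0,t']$, and Ladyzhenskaya's
argument \cite{Lad} applies. We integrate $-cJ\dot wX\varphi$ by parts in time;
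the resulting term $cJwXw$ cancels $-cJ(Xw)\dot\varphi$. This leaves
\[
 \|w(t')\|^2+\|\nabla Y(t')\|^2
 \lesssim\int_{t_0}^{t'}\{\|w(t)\|^2+\|\nabla Y(t)-\nabla Y(t')\|^2\}\dd t .
\]
Since $I$ is short, Gronwall's inequality gives $w=0$.
\end{proof}

\section{Energy estimates}\label{s4}
For $|v|<1$ we put $\alpha=\sqrt{1-v^2}$ and
$S_v(x,y)=\operatorname{Im}(x/\alpha+iy)^{1/2}$.

\begin{lemma}\label{Lreg}
For a smooth motion and strong data there is a solution such that
$w=u\circ\Theta_{\ell(t)}$ lies in $W^{1,\infty}(I;V_0)\cap W^{2,\infty}(I;L^2)$.
In a slit disc about the tip, with $v=\dot\ell(t)$, it has the form
\begin{equation}\label{dec}
 u=kS_v(x-\ell,y)+u^{\rm r},\qquad
 \dot u=-vk\,\partial_xS_v(x-\ell,y)+u^{\rm r}_1,
\end{equation}
where $k$, $\|u^{\rm r}\|_{H^2}$, and $\|u_1^{\rm r}\|_{H^1}$ belong to $L^\infty(I)$.
\end{lemma}

\begin{proof}
By \eqref{frame} with $\sigma=\ell$, the function $w$ has to solve a coercive
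hyperbolic problem with smooth coefficients in the fixed space $V_0$. The drift term
$-2\dot\ell JX\dot w$ is skew-symmetric up to a bounded operator, because $X$ is
tangent to the crack. We apply the Galerkin method \cite{Lad} to this problem and to
its time derivative, using a basis which spans the initial values. Since the data are
strong and $\ell$ is constant near $t_0$, the approximations of $\ddot w(t_0)$ are
bounded in $L^2$. This gives the first assertion.

Near the tip we now have
$\nabla_z\cdot(A-v^2e_1\otimes e_1)\nabla_zw\in L^2$, with $\partial_yw=0$ on the
crack. We recall from Grisvard \cite[Chapter 4]{Gri} that an $H^1$ function on a slit
disc, with Laplacian in $L^2$ and zero Neumann data on the slit, lies in
$H^2\oplus\R S_0$ near the tip, with the corresponding estimate. Rescaling $x$ gives
the first formula in \eqref{dec} when $A=\Id$. In general $A-\Id=O(|y|)$. Hence, on
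functions supported in a small disc, $\nabla_z\cdot(A-\Id)\nabla_z$ is a small
operator from $H^2\oplus\R S_v$ to $L^2$, and it does not change the boundary
condition.So the formula persists. The second formula follows from
$\dot u=\dot w-v\partial_xw$.
\end{proof}

The next proposition is the counterpart of the basic energy estimate in \cite{IT}.

\begin{proposition}\label{PE}
The solutions in Lemma \ref{Lreg} satisfy
\begin{equation}\label{EI}
 \frac{\mathrm d}{\mathrm dt}\E_\varepsilon
 =\frac\pi4(\varepsilon-\dot\ell)k^2+\varepsilon\B+(f,\dot u+\varepsilon Xu),
\end{equation}
\begin{equation}\label{EE}
 \sup_I\E+\int_Ik^2\dd t\lesssim\E(t_0)+\int_I\|f\|^2\dd t .
\end{equation}
\end{proposition}

\begin{proof}
We multiply the equation by $\dot u+\varepsilon Xu$, cut off within a distance
$\delta$ of the tip. The lips of the crack do not contribute, since $X$ is tangent to
them. The terms near the tip which contain $u^{\rm r}$, $u_1^{\rm r}$, or $A-\Id$ tend
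to zero with $\delta$. The remaining flux is $(\varepsilon-v)k^2$ times
\[
 \oint\Bigl\{\tfrac12\bigl((\partial_yS_v)^2-\alpha^2(\partial_xS_v)^2\bigr)\dd y
   +\partial_xS_v\,\partial_yS_v\dd x\Bigr\},
\]
taken from the lower lip to the upper lip around the tip. This integral is independent
of the contour, and the substitution $x=\alpha x'$ shows that it is independent of
$v$. For $v=0$ it equals
$\frac18\int_{-\pi}^\pi(\cos^2\theta+\sin^2\theta)\dd\theta=\frac\pi4$. This proves
\eqref{EI}. For $\varepsilon=-\varepsilon_0$ the first term on its right is at most
$-\frac\pi4(\varepsilon_0-c)k^2$, and Gronwall's inequality gives \eqref{EE}.
\end{proof}

By density, for a smooth motion and data of finite energy there is a solution with a
coefficient $k\in L^2(I)$, and \eqref{EI} and \eqref{EE} remain true. The constant in
\eqref{EE} does not involve $\ddot\ell$. Lemmas \ref{Llim} and \ref{Luniq} therefore
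give the following result.

\begin{proposition}\label{Pex}
For every motion $\ell$ and data $\sd$ of finite energy there is a unique weak
solution, and $\sup_I(\|u\|_V+\|\dot u\|)\lesssim\|\sd\|$. If motions $\ell_n$ with
$\ell_n(t_0)=\ell(t_0)$ converge uniformly to $\ell$, then the solutions converge
weakly in $V\times L^2$ at every time.
\end{proposition}

We now relate $K_h$ to $k$. For $\tau\in\R$ let
\[
 W_h(\tau)=\frac1\pi r^{-1/2}\sin\frac\theta2\;\rho_h(r-\tau).
\]
This solves the flat wave equation for $r>0$, with the Neumann condition on
$\theta=\pm\pi$. With the center at $(\ell(t),0)$, \eqref{defK} reads
\begin{equation}\label{KW}
 K_h(t)=(\dot u(t),W_h(0))+(u(t),\partial_\tau W_h(0)).
\end{equation}
In particular, $K_h(t)$ is continuous in $t$. For fixed $h$ it converges boundedly
under the convergence in Proposition \ref{Pex}. From
$\frac12\int u\sin\frac\theta2\dd\theta=\int\partial_\theta u\cos\frac\theta2\dd\theta$
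we also get
\begin{equation}\label{Kb}
 |K_h|\lesssim h^{-1/2}\|(\dot u,\nabla u)\|_{L^2(\{r<2h\})}.
\end{equation}
We denote by $\widetilde K_h$ the expression \eqref{defK} with $\dot u$ replaced by
$-\dot u$. It is the quantity $K_h$ for the time-reversed solution.

\begin{lemma}\label{LD}
The solutions in Lemma \ref{Lreg} satisfy $K_h\to a(\dot\ell)k$ and
$\widetilde K_h\to k/a(\dot\ell)$ a.e.
\end{lemma}

\begin{proof}
By \eqref{Kb} and $H^1\subset L^8$, the regular terms in \eqref{dec} contribute
$O(h^{1/4})$. By homogeneity, the singular terms contribute exactly
\[
 \frac k\pi\int_{-\pi}^\pi\sin\frac\theta2\,
 \operatorname{Im}\Bigl(\zeta^{1/2}-\frac v{2\alpha}\zeta^{-1/2}\Bigr)\dd\theta,
 \qquad
 \zeta=\frac{1+\alpha}{2\alpha}\,e^{i\theta}
   \Bigl(1+\frac{1-\alpha}{1+\alpha}e^{-2i\theta}\Bigr).
\]
In the binomial expansions of $\zeta^{\pm1/2}$, all terms but the first are orthogonal
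to $\sin\frac\theta2$. The result is $k(1+\alpha+v)/\sqrt{2\alpha(1+\alpha)}$. This
equals $a(v)k$, because $(1+\alpha+v)^2=2(1+\alpha)(1+v)$. Finally, $a(-v)=1/a(v)$.
\end{proof}

\begin{lemma}\label{Lrest}
If $\ell$ is constant on $[t,t+2h]$, then a solution with data of finite energy
satisfies
\[
 \Bigl|K_h(t)-\int\rho_h(\sigma)k(t+\sigma)\dd\sigma\Bigr|
 \lesssim h^{1/2}\sup_I\|\nabla u\|+\|f\|_{L^2(t,t+2h;L^2)}.
\]
\end{lemma}

\begin{proof}
By density we may assume \eqref{dec} on $[t,t+2h]$. The function $U=\M_\ell u$ solves
\[
 \ddot U-\partial_r^2U=\M_\ell\bigl(f+\nabla_z\cdot(A-\Id)\nabla_zu\bigr),\qquad
 U|_{r=0}=0,\qquad\partial_rU|_{r=0}=k .
\]
We integrate $(\partial_t+\partial_r)U$ along the incoming characteristics. It follows
that the difference to be estimated is
\[
 -\int_0^{2h}\!\!\int\bigl\{f(t+\sigma)W_h(-\sigma)
 -(A-\Id)\nabla_zu(t+\sigma)\cdot\nabla_zW_h(-\sigma)\bigr\}\dd z\dd\sigma .
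\]
It remains to use $|A-\Id|\lesssim r$ and
$\|W_h(-\sigma)\|+\|r\nabla_zW_h(-\sigma)\|\lesssim h^{-1/2}$.
\end{proof}

\section{Outgoing waves}\label{s5}
In this section $h$ is small and
\[
 \tau_0=h^{7/8},\qquad\eta=h^{29/32},\qquad\lambda=h^{-15/16},
\]
so that $h\ll\lambda^{-1}\ll\eta\ll\tau_0$. We call a quantity \emph{negligible} if it
is $O(h^N)$ for every $N$. Let $(\sigma,\xi)$ be the Fourier variables of $(t,x)$.
Given $\delta>0$, we put
\[
 \Lambda_j=\{|\xi+\sigma|\le j\delta|\sigma|,\ |\sigma|\ge\lambda/j\},
 \qquad j=1,\dots,4.
\]
The following lemma is a crude quantitative form of propagation of singularities
along a boundary; compare Melrose and Sj\"ostrand \cite{MS}. Its first step uses the
weight method of Combes and Thomas \cite{CT}, in the frequency variable.

\begin{lemma}\label{Lprop}
Let $0<c_1<c_2<1$ and $0<\delta\le(1-c_2)/40$. Let $D$ be $\R^2$ or $\{y>0\}$, and let
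$A$ be symmetric with $A-\Id\in C_0^\infty(\R^2)$ and $|A-\Id|\le\delta$. There is
$T_0>0$ with the following property. Suppose that $F=F_h$ is real and supported in
$\{\tau_0\le t\le2\tau_0,\ x\ge c_2t\}$, that
$\|F\|_{L^2(\R\times D)}\lesssim h^{-1}$, and that its Fourier transform is negligible
in $L^2$ outside $\Lambda_1$. Let $w$ solve $\ddot w-\nabla\cdot A\nabla w=F$ in $D$,
with the conormal boundary condition, and with $w=0$ for $t\le\tau_0$. Then $w$ is
negligible in $H^1(\{t\le T_0,\ x\le c_1t\})$. The time $T_0$ and the estimates are
uniform when $A-\Id$ ranges over a bounded subset of $C_0^\infty$.
\end{lemma}

\begin{proof}
We use twice the following observation. Let $m(t,x)$ satisfy
$|\partial^\alpha m|\le C_\alpha\eta^{-|\alpha|}$ for all multi-indices $\alpha$.
Since $\eta\lambda=h^{-1/32}$, multiplication by $m$ maps functions with spectrum in
$\Lambda_j$ to functions with spectrum in $\Lambda_{j+1}$, up to an operator of
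negligible norm on $L^2$ and on $H^1$. Let $N$ be arbitrary and
$\beta=N\log(1/h)$.

\medskip\noindent
{\bf Step 1.} We localize the frequencies of $e^{-\beta t}w$. Let $\widehat w$ and
$\widehat F$ be the Fourier transforms in $t$ of $e^{-\beta t}w$ and $e^{-\beta t}F$,
and put $\zeta=\beta+i\sigma$. Then
\begin{equation}\label{res}
 \zeta^2(\widehat w,\varphi)+(A\nabla\widehat w,\nabla\varphi)=(\widehat F,\varphi),
 \qquad\varphi\in H^1(D).
\end{equation}
By the observation, $e^{-\beta t}F$ is negligible outside $\Lambda_2$.
For $|\sigma|<\lambda/3$ we put $\psi=0$. For $|\sigma|\ge\lambda/3$ we put
\[
 \psi(\xi)=\mu\beta\min\Bigl\{\delta,
   \Bigl(\frac{|\xi+\sigma|}{|\sigma|}-2\delta\Bigr)_+\Bigr\},
\]
with $\mu>0$ to be chosen. Its Lipschitz constant is at most
$\mu\beta/|\sigma|\le h^{1/2}$, and $e^\psi\le h^{-\mu\delta N}$. The Fourier
transform of $A-\Id$ in $x$ decreases rapidly. Hence Young's inequality gives, for
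small $h$,
\[
 \|e^{\psi(D_x)}Ae^{-\psi(D_x)}-A\|_{L^2\to L^2}\le C_A\,\mu\beta/|\sigma|,
\]
where $C_A$ is independent of $N$ and $\mu$. Let $g=e^{\psi(D_x)}\widehat w$. We take
$\varphi=\zeta e^{\psi(D_x)}g$ in \eqref{res}, and the real part is
\[
 \beta\{|\zeta|^2\|g\|^2+(A\nabla g,\nabla g)\}
 \le2C_A\mu\beta\|\nabla g\|^2+|\zeta|\|g\|\|e^{\psi(D_x)}\widehat F\|.
\]
We fix $\mu=1/(8C_A)$ and obtain
$|\zeta|\|g\|+\|\nabla g\|\lesssim\|e^{\psi(D_x)}\widehat F\|$. Note that $\psi=0$ on
$\Lambda_2$, and that $e^\psi=h^{-\mu\delta N}$ outside $\Lambda_3$ when
$|\sigma|\ge\lambda/3$. Consequently, the $H^1$ norm of $e^{-\beta t}w$ is
$O(h^{-1})$, and that of its part outside $\Lambda_3$ is $O(h^{\mu\delta N-1})$.

\medskip\noindent
{\bf Step 2.} We estimate a weighted energy. Put $c_*=(c_1+c_2)/2$ and
\[
 p(\varsigma)=\int_{-\infty}^{\varsigma/\eta}(1+r^2)^{-M}\dd r,\qquad
 q=e^{-2\beta t}p(c_*t-x),\qquad m^2=e^{-2\beta t}p'(c_*t-x).
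\]
Let $\mathcal O$ denote quantities of size $O(h^{\mu\delta N-10})$. On the support of
$F$ we have $c_*t-x\le-(c_2-c_*)\tau_0$. We can therefore fix $M$ so large that the
terms containing $F$ below are $\mathcal O$.
With $e=\frac12(\dot w^2+A\nabla w\cdot\nabla w)$, the multiplier $q\dot w$ gives
\begin{equation}\label{wei}
 2\beta\iint qe=\iint m^2\{c_*e+\dot w\,(A\nabla w)\cdot e_1\}+\mathcal O .
\end{equation}
Let $Q=\|m(\dot w,\nabla w)\|_{L^2(\R\times D)}$, so that $Q\lesssim h^{-2}$ and
$Q^2\le4\iint m^2e$. By Step 1 and the observation, $mw$ has its spectrum in
$\Lambda_4$, up to $O(h^{\mu\delta N-3})$ in $H^1$. We have
$|\partial m|\lesssim\eta^{-1}m$ and $\eta\lambda\to\infty$. Plancherel's theorem thus
gives
\[
 \eta^{-1}\|mw\|\le o(1)Q+Ch^{\mu\delta N-4},\qquad
 \|m(\dot w+\partial_xw)\|\le(4\delta+o(1))Q+Ch^{\mu\delta N-4}.
\]
The first estimate and the multiplier $m^2w$ yield
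$\iint m^2e=\|m\dot w\|^2+o(1)Q^2+\mathcal O$. The second estimate yields
\[
 \iint m^2\dot w\,(A\nabla w)\cdot e_1\le-\|m\dot w\|^2+(5\delta+o(1))Q^2+\mathcal O .
\]
So the right-hand side of \eqref{wei} is at most
$(c_*-1+20\delta+o(1))\iint m^2e+\mathcal O\le\mathcal O$.

We choose $T_0=\mu\delta/4$. On $\{0\le t\le T_0,\ x\le c_1t\}$ we have
$q\gtrsim h^{2NT_0}$, so the integral of $e$ over this set is
$O(h^{\mu\delta N/2-10})$. The function $w$ itself is recovered by integrating along
the direction $(1,c_1,0)$. Since $N$ is arbitrary, the lemma follows.
\end{proof}

We return to the cracked domain. Let $\Phi\in C_0^\infty((1/2,2))$ be the primitive of
$2\rho(2\,\cdot)-\rho$. With the center at $(s,0)$, we put
\[
 Z^0(\tau)=\frac1\pi r^{-1/2}\sin\frac\theta2\;\Phi\Bigl(\frac{r-\tau}h\Bigr),
 \qquad\text{so that}\quad-\partial_\tau Z^0=W_{h/2}-W_h .
\]
This is a flat outgoing wave, with energy norm of size $h^{-1/2}$. We now correct it
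for the curvature of the path.

\begin{proposition}\label{PZ}
There are $T_0,h_0>0$ such that, for $s\in[0,L]$ and $h\le h_0$, there is a function
$Z$ with $(Z,\partial_\tau Z)\in C([-h/4,T_0];V_s\times L^2)$ and the following
properties, uniformly in $s$ and $h$.
\begin{enumerate}
\item[\rm(i)] $Z=Z^0$ for $\tau\le\tau_0$. Moreover, $Z(\tau)$ is supported in the
coordinate neighborhood and vanishes for $r\le c\tau_++h/8$.
\item[\rm(ii)] $\partial_\tau^2Z-\Delta Z=R$ weakly on $V_s$, where
$\|R\|_{L^1(0,T_0;L^2)}\lesssim h^{1/4}$.
\item[\rm(iii)] $\|Z(\tau)\|+\|\partial_\tau Z(\tau)\|_{V_s'}\lesssim h^{1/4}$ for
$0\le\tau\le T_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We take $(s,0)$ as the origin. Let $\chi=\chi_0(\tau/\tau_0)$, where $\chi_0$ is
smooth, $\chi_0=0$ on $(-\infty,1]$, and $\chi_0=1$ on $[2,\infty)$. By \eqref{coord},
$Z^0$ satisfies the Neumann condition exactly, and
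\[
 (\partial_\tau^2-\Delta)\{(1-\chi)Z^0\}
 =-F-(1-\chi)\nabla_z\cdot(A-\Id)\nabla_zZ^0,\qquad
 F=\chi''Z^0+2\chi'\partial_\tau Z^0 .
\]
The last term of the equation has $L^1L^2$ norm $O(\tau_0^2h^{-3/2})=O(h^{1/4})$.
It remains to solve the wave equation approximately with the source $F$.

\medskip\noindent
{\bf Step 1.} We treat one angular sector. Let $c<c_0<c_1<c_2<1$, let $\delta$ be as
in Lemma \ref{Lprop}, and let $\omega>0$ satisfy $1-\cos\omega\le\delta/2$. Let $F_i$
be the product of $F$ with a smooth function of $\theta$ supported in
$|\theta-\theta_i|\le\omega$, and put $\mathbf e=(\cos\theta_i,\sin\theta_i)$.
If $\theta_i=\pm\pi$, we take $D=\{\pm y>0\}$. Otherwise we take $D=\R^2$ and assume
that the sector misses the crack.

Let $\Phi^\sharp$ be obtained from $\Phi$ by a smooth even Fourier multiplier which
vanishes for frequencies below $2h\lambda$ and equals $1$ above $4h\lambda$.
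The Fourier transform of $\Phi$ vanishes to order $16$ at the origin, so that
$\|\Phi-\Phi^\sharp\|_{C^1}\lesssim(h\lambda)^{17}$. We define $F_i^\sharp$ by
replacing $\Phi$ with $\Phi^\sharp$ in $F_i$, and multiplying by a cutoff in $r/\tau$
which equals $1$ near $1$ and is supported in $|r/\tau-1|\le\delta$. Then
\[
 \|F_i-F_i^\sharp\|_{L^1L^2}\lesssim\tau_0^{1/2}h^{-1}(h\lambda)^{17}=h^{1/2}.
\]
The function $F_i^\sharp$ is supported in $z\cdot\mathbf e\ge c_2\tau$, and its $L^2$
norm is $O(h^{-1})$. It is a superposition of waves $e^{i\varrho(r-\tau)}$ with
$|\varrho|\ge2\lambda$, whose amplitudes are smooth on the scale $\tau_0$ and decrease
rapidly in $h\varrho$. Rotate the axes so that $\mathbf e=e_1$. Then the
$(\tau,x)$-gradient of the phase satisfies $|\xi+\sigma|\le\frac\delta2|\sigma|$ and
$|\sigma|\ge2\lambda$. Since $\tau_0\lambda=h^{-1/16}$, integration by parts shows
that the Fourier transform of $F_i^\sharp$ is negligible outside $\Lambda_1$.

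We cut off $A-\Id$ outside a small disc, so that $|A-\Id|\le\delta$, and apply
Lemma \ref{Lprop} with the source $F_i^\sharp$. The solution $w_i$ is supported in
$r\le(1+\delta)\tau$. If $T_0$ is small, the cutoff of $A$ therefore has no effect for
$\tau\le T_0$. Put $Z_i=\chi_1(z\cdot\mathbf e/\tau)w_i$, where $\chi_1$ is smooth,
$\chi_1=0$ below $c_0$, and $\chi_1=1$ above $c_1$. By the lemma, $Z_i$ solves the same
equation as $w_i$ up to a negligible error in $L^2$. In the half-plane case it also
keeps the Neumann condition, since $A=\Id$ on $y=0$. Its support lies in
\begin{equation}\label{supp}
 \{\tau\ge\tau_0,\ z\cdot\mathbf e\ge c_0\tau,\ r\le(1+\delta)\tau\}.
\end{equation}

\medskip\noindent
{\bf Step 2.} We sum over the sectors. First we apply Step 1 with $\theta_i=\pm\pi$
and any admissible constants, and call the half-width $\omega_1$. The two functions
$Z_i$ are supported behind the tip, on opposite sides of the crack. Extended by zero,
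they belong to $V_s$ and satisfy their equations weakly on $V_s$. The rest of $F$ is
supported in $|\theta|\le\pi-\omega_1/2$. For it we use finitely many narrower
sectors, with $c_0$ so close to $1$ that $c_0/(1+\delta)>\cos(\omega_1/4)$. The
corresponding sets \eqref{supp} do not meet the crack.
Thus $Z=(1-\chi)Z^0+\sum_iZ_i$ satisfies (i) and (ii).

Finally, $\|Z^0(0)\|\lesssim h^{1/2}$. The function $\partial_\tau Z^0(0)$ is
supported in $r\le2h$, so H\"older's inequality and $H^1\subset L^8$ give
$\|\partial_\tau Z^0(0)\|_{V_s'}\lesssim h^{3/4}h^{-1/2}$. Hence (iii) follows from
(ii) by the estimate in $L^2\times V_s'$ for the wave equation with the fixed crack
$\Gamma_s$.
\end{proof}

\section{Estimates for the localized term}\label{s6}
From now on $|I|\le T_0/2$. We indicate the dependence on the motion by writing
$K_h[\ell]$.

\begin{lemma}\label{Lsplit}
Let $|I|<T_0$.
\begin{enumerate}
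\item[\rm(i)] For strong data, $K_h[\ell]$ converges uniformly on $I$ to a continuous
function $K[\ell]$. The rate of convergence is $O(h^{1/4})$, uniformly over all
motions with the given initial value.
\item[\rm(ii)] If two such motions agree at a time $t$, then
$|K[\ell_1](t)-K[\ell_2](t)|\lesssim\|\sd\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $t\in I$ and put $s=\ell(t)$. Let $Y(t')=Z(t-t')$, with $Z$ as in
Proposition \ref{PZ}, and put
\[
 E(t')=(\dot u,\dot Y)+(\nabla u,\nabla Y).
\]
By \eqref{KW}, the flat wave equation for $Z^0$, and $|A-\Id|\lesssim r$, we have
$K_{h/2}(t)-K_h(t)=E(t)+O(h^{1/2}\|\sd\|)$.

By Proposition \ref{PZ}\,(i), $Y(t')$ vanishes near the arc between $\gamma(s)$ and
$\gamma(\ell(t'))$. After a mollification in time, $\dot Y$ is therefore a test
function in \eqref{weak}. Likewise $u(t')$, cut off near that arc, is a test function
in the equation for $Y$. Combining the two identities and removing the mollification,
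we find
\[
 E(t)=E(t_0)+\int_{t_0}^t\{(f,\dot Y)+(\dot u,R(t-t'))\}\dd t'.
\]
Consequently,
\begin{equation}\label{split}
 K_{h/2}(t)-K_h(t)=\Bigl\{(u_1,\dot Y(t_0))+(\nabla u_0,\nabla Y(t_0))
   +\int_{t_0}^t(f,\dot Y)\dd t'\Bigr\}+O(h^{1/4}\|\sd\|).
\end{equation}
The expression in braces is the principal part. It depends on the motion only through
$\ell(t)$.

For strong data we claim that it is $O(h^{1/4})$. We have
$(\nabla u_0,\nabla Y)=-(\Delta u_0,Y)$, and we integrate the last term by parts in
time. Proposition \ref{PZ}\,(iii) then applies to both terms. If $\ell(t_0)\le s$,
then $u_1\in V_s$, and it applies to the first term too. Otherwise we modify $u_1$ in
the disc $r<r_1=c(t-t_0)$, where $\dot Y(t_0)$ vanishes. There we replace it by
\[
 \bar u+\chi_2(r/r_1)\{u_1(r_1^2/r,\theta)-\bar u\},
\]
where $\bar u$ is the mean of $u_1$ over $r_1<r<2r_1$, and $\chi_2$ is a cutoff with
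$\chi_2(1)=1$ which vanishes below $1/2$. The new function belongs to $V_s$. By
Poincar\'e's inequality and scaling, its norm is $\lesssim\|u_1\|_V$. This proves the
claim, and (i) follows by summing \eqref{split} over dyadic $h$.

For (ii) we subtract the relations \eqref{split} for the two motions. The principal
parts cancel. We sum over $h\le h_0$ and use \eqref{Kb} for $K_{h_0}$.
\end{proof}

\begin{proposition}\label{PK}
For data of finite energy, $K_h[\ell]$ converges in $L^2(I)$ to a function $K[\ell]$,
and $\|K[\ell]\|_{L^2(I)}\lesssim\|\sd\|$. If motions $\ell_n$ with
$\ell_n(t_0)=\ell(t_0)$ converge uniformly to $\ell$, then $K[\ell_n]\to K[\ell]$ in
$L^2(I)$. For a smooth motion, $K=a(\dot\ell)k$.
\end{proposition}

\begin{proof}
First let the data be strong. For fixed $h$ we have $K_h[\ell_n]\to K_h[\ell]$
boundedly. By Lemma \ref{Lsplit}\,(i), the same holds for $K$. For smooth motions,
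Lemma \ref{LD} and \eqref{EE} give $K=a(\dot\ell)k$ and
\begin{equation}\label{KL2}
 \|K[\ell]\|_{L^2(I)}\lesssim\|\sd\|.
\end{equation}
By approximation, \eqref{KL2} holds for all motions.

Next we show that $K_h$ satisfies the same bound, uniformly in $h$. We prolong $f$ by
reflection to an interval of length $3T_0/4$, and we take $h<T_0/16$. On that interval
we consider the stopped motion and the delayed motion
\[
 \ell^t(t')=\ell(\min\{t',t\}),\qquad
 \ell_\sigma(t')=\ell(\max\{t'-\sigma,t_0\}),
\]
where $t\in I$, $0<\sigma<2h$, and $\ell$ is taken constant after $t_1$. For the
stopped motion we have $K[\ell^t]=k$ a.e.\ after time $t$. This follows from
Lemma \ref{Lrest}, applied at all later times, on letting $h\to0$. Applying that lemma
at time $t$, we obtain
\[
 |K_h[\ell](t)|\le\int|\rho_h(\sigma)|\,|K[\ell^t](t+\sigma)|\dd\sigma+C\|\sd\|.
\]
The motions $\ell^t$ and $\ell_\sigma$ agree at the times $t_0$ and $t+\sigma$. By
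Lemma \ref{Lsplit}\,(ii), we may therefore replace $\ell^t$ by $\ell_\sigma$ in this
inequality. Minkowski's inequality and \eqref{KL2} for $\ell_\sigma$ now give
$\|K_h[\ell]\|_{L^2(I)}\lesssim\|\sd\|$.

This bound is uniform in $h$ and $\ell$, and $K_h$ is linear in the data. All the
assertions thus extend to data of finite energy by density.
\end{proof}

\section{Existence of solutions I}\label{s7}
\begin{proof}[Proof of Theorem \ref{Th1}]
We choose $c\in(\|\dot\ell\|_{L^\infty},1)$ and divide $[0,T]$ into short intervals.
Propositions \ref{Pex} and \ref{PK} give existence, uniqueness, and $K_h\to K$ in
$L^2(0,T)$. By time reversal, $\widetilde K_h$ also has a limit $\widetilde K$ in
$L^2(0,T)$. We put
\[
 k^+=K/a(\dot\ell),\qquad k^-=a(\dot\ell)\widetilde K .
\]
These functions are defined by $u$ alone. It remains to prove \eqref{bal} and the
strong continuity.

Let $I=[t_0,t_1]$ be any short subinterval. Take smooth motions $\ell_n\to\ell$ in
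$W^{1,1}(I)$ which agree with $\ell$ at both ends. Let $u_n$ and $\widetilde u_n$ be
the solutions for $\ell_n$ and $f$ which have the same Cauchy data as $u$ at $t_0$ and
at $t_1$, respectively. Both converge weakly to $u$ at every time. By
Proposition \ref{PK} and its time reversal, their coefficients $k$ converge in
$L^2(I)$ to $k^+$ and to $k^-$, respectively.

The difference $z_n=u_n-\widetilde u_n$ solves the equation without force and tends
weakly to zero. We apply the polarized form of \eqref{EI} to the pair $(u_n,z_n)$.
The Cauchy data of $u_n$ are those of $u$ at $t_0$, and those of $u+z_n$ at $t_1$.
Hence
\begin{equation}\label{def}
 \E_\varepsilon(z_n)(t_1)-\varepsilon\int_I\B(u_n,z_n)\dd t
 =\frac\pi4\int_I(\varepsilon-\dot\ell)k^+(k^+-k^-)\dd t+o(1).
\end{equation}
Let $|\varepsilon|\le\varepsilon_0$ and $e_n=\E(z_n)(t_1)$. By \eqref{EE} backward in
time, $\sup_I\E(z_n)\lesssim e_n$. So the left-hand side of \eqref{def} is at least
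$C^{-1}e_n-C|I|e_n^{1/2}\ge-C'|I|^2$, with constants independent of $I$ and $n$.
We let $n\to\infty$, divide by $|I|$, and shrink $I$ to a Lebesgue point. This gives
\[
 (\pm\varepsilon_0-\dot\ell)\,k^+(k^+-k^-)\ge0\qquad\text{a.e.}
\]
Since $|\dot\ell|<\varepsilon_0$, it follows that $k^+(k^+-k^-)=0$. Now \eqref{def}
with $\varepsilon=0$ gives $e_n\to0$, and \eqref{EE} for $z_n$ gives $k^+=k^-$. We
write $k$ for their common value.

Since $e_n\to0$, we can pass to the limit in the integrated form of \eqref{EI} with
$\varepsilon=0$. As $I$ is arbitrary, we obtain the energy balance with
$G=\frac\pi4k^2$ between any two times, and this $G$ is \eqref{GK}. In particular $\E$
is continuous, which together with weak continuity gives strong continuity. The
balance also shows that $\E(u_n)\to\E(u)$ at every time in $I$. So $u_n$ converges
strongly, and \eqref{EI} passes to the limit for every $\varepsilon$ and $\vartheta$.
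\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
By \eqref{GK}, the law \eqref{Gr2} compares $\frac\pi4K^2$ with
$a(v)^2G_c(s,v)$ at $(s,v)=(\ell,\dot\ell)$. The latter function is continuous, and
strictly increasing in $v$. Hence \eqref{Gr2} is equivalent to
$\dot\ell=\mathcal V(\ell,K)$, where $\mathcal V\colon[0,L]\times\R\to[0,v_*]$ is
continuous.

We fix $c\in(v_*,1)$. Let $|I|\le T_0/2$, and let a position $s_0$ and data of finite
energy be given at $t_0$. The functions $\ell\colon I\to[0,L]$ with $\ell(t_0)=s_0$
and $0\le\dot\ell\le v_*$ form a compact convex subset of $C(I)$. The map
\[
 \ell\longmapsto\min\Bigl\{L,\ s_0+\int_{t_0}^t\mathcal V(\ell,K[\ell])\dd t'\Bigr\}
\]
sends this set into itself, and it is continuous by Proposition \ref{PK}. Schauder's
theorem gives a fixed point. The length $T_0$ does not depend on $s_0$ or on the data,
so finitely many such steps reach the time $T$.
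\end{proof}

When $G_c=G_c(s)$, the function in this proof is
$\mathcal V=\min\{v_*,\mathcal V_0\}$, where
\begin{equation}\label{V0}
 \mathcal V_0(s,K)=\Bigl(\frac{\pi^2K^4-16G_c(s)^2}{\pi^2K^4+16G_c(s)^2}\Bigr)_+<1 .
\end{equation}
The equation $\dot\ell=\mathcal V_0(\ell,K)$ is equivalent to \eqref{Gr}.

\begin{proof}[Proof of Theorem \ref{Th3} (ii)]
For strong data the limit $K(0)$ exists by Lemma \ref{Lsplit}, and by \eqref{defK} it
depends only on $(u_0,u_1)$. We choose $v_*\in(\mathcal V_0(0,K(0)),1)$ and apply
Theorem \ref{Th2}. By Lemma \ref{Lsplit}, $K$ is continuous near $t=0$. Hence
$\mathcal V_0(\ell,K)<v_*$ and $\ell<L$ on some interval $[0,T_1]$. On that interval
$\ell$ is of class $C^1$ and satisfies \eqref{Gr}.
\end{proof}

\section{Existence of solutions II}\label{s8}
We finally prove Theorem \ref{Th3}\,(i), by removing the limiting speed. Here $\gamma$
is straight, so $A=\Id$. Proposition \ref{PZ} then holds with $Z=Z^0$ and $R=0$, and
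with $T_0$ and the constants independent of $c$. Let $|I|\le T_0/2$, and let $s_0$ and
data $\sd$ of finite energy be given at $t_0$.

Take $c_j\uparrow1$. Let $(u_j,\ell_j)$ be the solution on $I$ constructed in the
proof of Theorem \ref{Th2} with $v_*=c_j$, and let $v_j$, $K^j$, and $k_j$ be its
speed and its coefficients. For nondecreasing motions, \eqref{bal} with
$\varepsilon=0$ bounds the energy, and then the coefficient of $\varepsilon$ bounds
$\int G$. Thus every solution for $\ell_j$ satisfies
\begin{equation}\label{unif}
 \sup_I(\|u\|_V+\|\dot u\|)+\|k\|_{L^2(I)}\le C\|\text{data}\|,
\end{equation}
with $C$ independent of $j$. By Lemma \ref{Llim} we may assume that $\ell_j\to\ell$
uniformly and that $u_j$ converges weakly, at every time, to a weak solution $u$ for
$\ell$.

\medskip\noindent
{\bf Step 1.} We prove the convergence of the speeds. Take strong data $\sd^m$ with
$\|\sd^m-\sd\|\le1/m$, and let $u_j^m$ be the corresponding solution for $\ell_j$.
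In the present case \eqref{split} has no error term, and $W_{h_0}$ is also an exact
solution. Hence the coefficient $K$ of $u_j^m$ equals $\mathbf K^m(t,\ell_j(t))$.
Here $\mathbf K^m$ is independent of $j$ and continuous on the closed set
$\{0\le s-s_0\le t-t_0,\ s\le L\}$, being a uniform limit of continuous functions.
By \eqref{unif},
\begin{equation}\label{app}
 \|k_j-\mathbf K^m(\cdot,\ell_j)/a(v_j)\|_{L^2(I)}\le C/m .
\end{equation}
Where $v_j>0$ we have $|k_j|\ge k_c=(4\min G_c/\pi)^{1/2}$. So \eqref{app} shows that
the set where $a(v_j)>1+2\sup|\mathbf K^m|/k_c$ has measure $O(m^{-2})$, uniformly in
$j$. In other words, $a(v_j)$ is bounded in measure.

We multiply the difference in \eqref{app} by $a(v_j)$ and recall that
$\mathbf K^m(\cdot,\ell_j)$ converges uniformly. It follows that $K^j$ converges in
measure to a finite function $K$. Hence $v_j\to\dot\ell$ in measure, where
$\dot\ell=\mathcal V_0(\ell,K)<1$ on $\{\ell<L\}$ and $\dot\ell=0$ on $\{\ell=L\}$.
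By \eqref{app} again, $k_j$ converges in $L^2(I)$ to $k=K/a(\dot\ell)$. Thus
$G=\frac\pi4k^2$ satisfies \eqref{Gr} a.e.\ on $\{\ell<L\}$.

\medskip\noindent
{\bf Step 2.} We show that $\dot u_j(t_2)$ converges strongly for each $t_2\in I$.
By \eqref{unif} it suffices to show that $\{\dot u_j^m(t_2)\}_j$ is precompact in
$L^2$ for each $m$. Write $\sd^m=(w_0,w_1,g)$, and let $u_j'$ be the solution for
$\ell_j$ with the data $(w_1,\Delta w_0+g(t_0),\dot g)$. By \eqref{unif},
$u'_j(t_2)$ is bounded in $V$, hence precompact in $L^2$.

Let $\phi$ be smooth, and let $\widetilde u$ be the solution for $\ell_j$ without
force such that $(\widetilde u,\dot{\widetilde u})(t_2)=(0,\phi)$. We use the
polarized energy balance for the pair $(u_j^m,\widetilde u)$. We also test the
equations for $u_j'$ and $\widetilde u$ with each other. Together these give
\[
 (\dot u_j^m(t_2)-u_j'(t_2),\phi)
 =-\frac\pi2\int_{t_0}^{t_2}v_j\,\mathbf K^m(t,\ell_j(t))\,\widetilde K(t)\dd t,
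\]
where $\widetilde K$ belongs to $\widetilde u$. Pairing $\widetilde u$ with the exact
solution $W_h(t'-t)$ between the times $t$ and $t_2$, and letting $h\to0$, we find
$\widetilde K(t)=-(\M_{\ell_j(t)}\phi)(t_2-t)$.

The map $(t,\theta)\mapsto(\ell_j(t),0)+(t_2-t)(\cos\theta,\sin\theta)$ is Lipschitz
and injective, with Jacobian $(t_2-t)(1-v_j\cos\theta)$ in absolute value. Therefore
$\dot u_j^m(t_2)-u_j'(t_2)=H_j$, where $H_j$ vanishes off the image of this map and is
given on it by
\[
 H_j=\frac{v_j\mathbf K^m\sin(\theta/2)}{2(t_2-t)^{1/2}(1-v_j\cos\theta)} .
\]
This is the retarded field familiar from \cite{Es}. Its norm is
\[
 \|H_j\|^2=\frac14\int_{t_0}^{t_2}\!\!\int_{-\pi}^\pi
   (v_j\mathbf K^m)^2\frac{\sin^2(\theta/2)}{1-v_j\cos\theta}\dd\theta\dd t .
\]
The last quotient is at most $1$ whenever $0\le v_j<1$. Since $\dot\ell<1$ a.e., the
same formulas with $\ell$ in place of $\ell_j$ define a function $H\in L^2$. By
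dominated convergence, $(H_j,\phi)\to(H,\phi)$ and $\|H_j\|\to\|H\|$. Hence
$H_j\to H$ strongly, and the precompactness follows.

\medskip\noindent
{\bf Step 3.} We test the equations for $u_j$ and $u$ with $u_j$ and $u$,
respectively. Step 2 then gives
$\int_I\|\nabla u_j\|^2\dd t\to\int_I\|\nabla u\|^2\dd t$. So a subsequence converges
strongly in $V\times L^2$ at almost every time. At those times we pass to the limit in
\eqref{bal}, and we conclude that $G$ is the energy release rate of $u$ on $I$.
We restart the construction at one such time in the second half of $I$. Since $T_0$ is
fixed, finitely many steps cover $[0,T]$. This proves Theorem \ref{Th3}.\qed

\end{document}
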